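\documentclass[a4paper]{article}

\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
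\newcommand{\hh}{{\widehat h}}
\newcommand{\ov}{\overline}

\title{A uniform Mordell--Lang bound\\ with base independent of the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a subvariety of dimension $d$ and degree $D$ in an abelian variety of dimension $g$, in characteristic zero. We show that the points of $X$ in a subgroup of rank $r$ are covered by at most $c(g,D,\varepsilon)(d!\sqrt{d+1}+\varepsilon)^r$ cosets contained in $X$. Thus the base of the exponential in the theorem of Gao, Ge and K\"uhne need depend on neither the degree nor the ambient dimension. For simple abelian varieties the base tends to $1$ as $g/d^2\to\infty$. For these varieties, this answers in every dimension a question asked by Gao and Habegger for curves.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

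Vojta's proof of the Mordell conjecture \cite{Vojta1991}, and its extension by Faltings to subvarieties of abelian varieties \cite{Faltings1991,Faltings1994}, divide a group of rank $r$ into cones. The bounds they produce are therefore exponential in $r$. For a curve in its Jacobian the base of this exponential is an absolute constant: Bombieri obtained $7$ for the points of large height \cite{Bombieri1990}, and Alp\"oge lowered it to $1.872$ \cite{Alpoge2018}. After the uniform bounds of Dimitrov--Gao--Habegger \cite{DGH2021} and K\"uhne \cite{Kuhne2021}, Gao and Habegger asked whether the base can tend to $1$ with the genus $g$ \cite[Question~1.19]{Habegger2022}. Yu, Yuan and Zhou proved that it can, with base $1+3(\log g)/g$ \cite[Theorem~1.2]{YYZ2026}.

For a subvariety of dimension $d$ and degree $D$ in a polarized abelian variety $(A,L)$ of dimension $g$, the known bases are much larger. R\'emond bounded the number of cosets by $(c(A,L)D)^{g^{5(d+1)^2}(r+1)}$ \cite{Remond2000}. Gao, Ge and K\"uhne removed the dependence on $A$ and obtained $c(g,D)^{r+1}$ \cite[Theorem~1.1]{GGK}; Han, Luo and Yu extended uniformity to semi-abelian varieties \cite{HLY2026}. In these results the base depends on the degree, because the cones in the higher-dimensional Vojta inequality become narrower as the degree grows.

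We remove this dependence, together with the dependence of the base on $g$. For integers $e\geqslant1$ and $k\geqslant0$ put
\begin{equation}\label{eq:base}
 t_k=\min\Bigl\{\frac{k}{k+1},\frac ke\Bigr\},\qquad
 b(d,e)=\prod_{k=1}^d\frac{1}{\sqrt{(1-t_k)(1-t_{k-1})}}.
\end{equation}
Subvarieties are closed and integral. A \emph{coset} is a translate of an abelian subvariety, possibly a point, and the rank of a group $\Gamma$ is $\dim_\bQ\Gamma\otimes\bQ$.

\begin{theorem}\label{thm:main}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field $K$ of characteristic zero, whose simple factors have dimension at least $e$. Let $X\subset A$ be a subvariety of dimension $d$, and of degree $D$ for some ample line bundle on $A$. Let $\Gamma\subset A(K)$ be a subgroup of finite rank $r$. For every $\varepsilon>0$, the set $X(K)\cap\Gamma$ is covered by at most
\[ c(g,D,\varepsilon)\,\bigl(b(d,e)+\varepsilon\bigr)^r\]
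cosets contained in $X$.
\end{theorem}

The choice $e=1$ imposes no condition on $A$, and for simple $A$ one may take $e=g$. From \eqref{eq:base},
\begin{equation}\label{eq:base-values}
 b(d,1)=d!\sqrt{d+1},\qquad
 b(d,e)\leqslant\exp\Bigl(\frac{d^2}{2(e-d)}\Bigr)\quad(e>d).
\end{equation}
For example, the base $3.47$ works for every surface in every abelian variety. The theorem also applies to points of higher degree on curves.

\begin{corollary}\label{cor:divisors}
Let $C$ be a smooth projective curve of genus $g$ over a number field $F$, with geometrically simple Jacobian $J$, and let $r$ be the rank of $J(F)$. For $1\leqslant d<g$ and $\varepsilon>0$, the effective $F$-rational divisors of degree $d$ on $C$ lie in at most
\[ c(g,\varepsilon)\Bigl(\exp\Bigl(\frac{d^2}{2(g-d)}\Bigr)+\varepsilon\Bigr)^r\]
linear equivalence classes.
\end{corollary}

Indeed, after subtracting one of them, these classes are points of $J(F)$ on a translate of the image of $C^d$ in $J$. This translate has degree $g!/(g-d)!$ and contains no coset of positive dimension.

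\begin{remark}
Our constant $c(g,D,\varepsilon)$ is not explicit, unlike the constant for curves in \cite{YYZ2026}. We do not claim that $b(d,e)$ is optimal, and we do not decide whether a bound subexponential in $r$ holds.
\end{remark}

We now fix our conventions. Until the end of Section~\ref{sec:count} the ground field is $\Qbar$. Line bundles are written additively. A \emph{polarization} $L$ will mean four times a symmetric ample line bundle; it is very ample and determined by its numerical class. Let $\ov L$ denote $L$ with its canonical adelic metric. Write $\abs x^2=\langle x,x\rangle$ for the N\'eron--Tate height, and put $H_A=\max\{1,h_{\mathrm{Fal}}(A)\}$, with the stable Faltings height. Heights and arithmetic intersection numbers are absolute, with local weights $n_v=[F_v:\bQ_v]/[F:\bQ]$ over a number field $F$ of definition.

For a subvariety $Y\subset A$ of dimension $u$, let $\mu(Y)$ be the essential minimum of $\abs\cdot^2$ on $Y$, and set
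\[ \hh(Y)=\frac{(\ov L^{u+1}\cdot Y)}{(u+1)\deg Y},\qquad H(Y)=\mu(Y)+H_A.\]
Zhang's inequalities \cite{Zhang1995} read $\hh(Y)\leqslant\mu(Y)\leqslant(u+1)\hh(Y)$. We say that $Y$ has \emph{size at most $D$} if $\dim A$, $\deg A$ and $\deg Y$ are at most $D$. The symbols $O(\cdot)$ and $\ll$, and the word \emph{bounded}, refer to constants depending only on $D$ and on the other numerical parameters fixed in the statement at hand. They never depend on heights, on $\Gamma$, or on $r$.

We say that $Y$ \emph{generates} $A$ if $Y-Y$ lies in no proper abelian subvariety. Suppose that $Y$ has positive dimension, generates $A$, and has finite stabilizer. Its cosets of positive dimension are then not Zariski dense \cite{Kawamata1980}, and the gap principle \cite[Theorem~1.2]{GGK} gives $\mu(Y)\gg H_A$. Hence
\begin{equation}\label{eq:gap}
 H(Y)\ll\hh(Y).
\end{equation}

The main step of the proof is a change of polarization. In Section~\ref{sec:reduction} we pass to a quotient of $A$ and choose a polarization for which the tangent spaces of the image of $X$ are nearly isotropic on average. This imitates the normalization of Brascamp--Lieb data \cite{Barthe1998,BCCT2008}. In this position the admissible cones depend only on a ratio of dimensions. Sections~\ref{sec:section} and~\ref{sec:index} prove a Vojta inequality for these wide cones. The auxiliary bundle is not nef; we obtain its sections from Demailly's Morse inequalities, and their heights from the arithmetic Siu inequality, as Yuan did for curves \cite{Yuan2025}. The zero estimate follows Faltings and R\'emond \cite{Faltings1991,Remond2005}, with distinct factors and separate height thresholds as in \cite{Dill2020,Jiang2026}. For points of comparable height we use lower bounds for heights of translates in place of Mumford's inequality, an idea also found in \cite{Yuan2025,YYZ2026,HLY2026}. Section~\ref{sec:count} contains the count, and the appendix proves the local estimate.

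\paragraph{AI disclosure}
This paper, including its proofs, was written by a large language model.

\section{Reduction to a balanced subvariety}\label{sec:reduction}

We start with some standard estimates. By stratifying fine moduli spaces, one sees that the pairs $(A,L)$ of bounded dimension and degree are the fibers of finitely many abelian schemes $\mathcal A\subset\bP^n_S$ over affine varieties $S$, with $L=\mathcal O(1)$. By the comparison of the Faltings height with the modular height \cite[\S3]{Faltings1983}, the point $\sigma\in S(\Qbar)$ corresponding to $A$ satisfies $h(\sigma)\ll H_A$. We always use such an embedding. Tate's limit process, carried out over $S$, shows that the logarithms of the canonical metric and of the maximum metric on $\mathcal O(1)$ differ at each place $v$ by at most some $\gamma_v\geqslant0$, where
\begin{equation}\label{eq:metrics}
 \sum_v n_v\gamma_v\ll H_A.
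\end{equation}

In particular $h(x)=\abs x^2+O(H_A)$. If $Y$ has bounded size and its Chow form has height $h(Y)$, then $H(Y)\ll h(Y)+H_A\ll H(Y)$. The Chow form provides equations for $Y$ of bounded degree and height $O(H(Y))$, which generate the ideal of $Y$ at each smooth point. Suppose also that $Y'$ has bounded size and that $U$ is a form of bounded degree. The geometric and arithmetic B\'ezout theorems \cite{BGS1994} show that $Y\cap Y'$ and $Y\cap\{U=0\}$ have boundedly many components $Z$, of bounded degree, with respectively
\begin{equation}\label{eq:bezout}
 H(Z)\ll H(Y)+H(Y'),\qquad H(Z)\ll H(Y)+h(U).
\end{equation}

By a \emph{polarized quotient} of $(A,L)$ we mean the map $\phi\colon A\to A'=A/B$, for an abelian subvariety $B\neq A$, together with a polarization $L'$ on $A'$. Its \emph{complexity} is $(\phi^*L'\cdot L^{g-1})$, where $g=\dim A$. Degrees and heights on $A'$ are taken with respect to $L'$.

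\begin{lemma}\label{lem:quotients}
Let $Y\subset A$ have bounded size. There are boundedly many abelian subvarieties of bounded degree in $A$, and boundedly many polarized quotients of bounded complexity. For such a quotient, $\phi(Y)$ has bounded size, and
\[ \abs{\phi(x)}\ll\abs x,\qquad H(\phi(Y))\ll H(Y).\]
If $Z'\subset A'$ is a subvariety of bounded degree, then $Y\cap\phi^{-1}(Z')$ has boundedly many components $Z$, of bounded degree, with $H(Z)\ll H(Y)+\mu(Z')$.
\end{lemma}

\begin{proof}
Identify $\NS(A)_\bQ$ with the symmetric elements of $\End(A)_\bQ$ by means of $L$. Integral classes have bounded denominator. So does the orthogonal projector onto an abelian subvariety of bounded degree. The symmetric endomorphisms form a lattice of bounded rank, whose nonzero elements have operator norm at least $1$. A ball of bounded radius contains boundedly many of them, which gives both finiteness assertions.

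The element attached to $\phi^*L'$ has bounded denominator and bounded nonnegative eigenvalues. Its characteristic polynomial therefore lies in a finite set. Consequently its nonzero eigenvalues are bounded below, and the projector onto its kernel has bounded denominator. Thus $B$ and its complement $B^\perp$ have bounded degree, the isogeny $B^\perp\to A'$ has bounded degree, and $L$ and $\phi^*L'$ are comparable on $B^\perp$. Since $h_{\mathrm{Fal}}(B)+h_{\mathrm{Fal}}(A')=h_{\mathrm{Fal}}(A)+O(1)$ and $h_{\mathrm{Fal}}(B)$ is bounded below, we have $H_{A'}\ll H_A$. As $cL-\phi^*L'$ is nef for a bounded $c$, the assertions on $\phi(x)$ and $\phi(Y)$ follow. Finally,
\[\phi^{-1}(Z')=B+\bigl(B^\perp\cap\phi^{-1}(Z')\bigr)\]
has bounded degree and essential minimum $O(\mu(Z'))$, because torsion points are dense in $B$. Now apply \eqref{eq:bezout}.
\end{proof}

Over $\bC$, the polarization is a hermitian form on $\Lie A$, and we represent $c_1(L)$ by the corresponding invariant form. Let $Y$ have dimension $u\geqslant1$. For a smooth point $y$, let $P_y$ be the orthogonal projector of $\Lie A$ onto the tangent space of $Y$ at $y$. Define
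\[ \nu_Y=\frac{c_1(L)^u|_Y}{\deg Y},\qquad T_Y=\int_YP_y\,d\nu_Y(y).\]
Then $\nu_Y$ is a probability measure, $0\leqslant T_Y\leqslant1$, and $\tr T_Y=u$.

This operator is algebraic in nature. Let $\Delta\colon Y\times A\to A$ be the difference map, and put
\[ M_Y=\frac{p_{2*}\bigl(\Delta^*c_1(L)^{u+1}\bigr)}{(u+1)\deg Y}\in\NS(A)_\bQ.\]
The Gram determinant of an orthonormal basis of the tangent space at $y$ together with a vector $\xi$ is $\norm{\xi-P_y\xi}^2$. Integration along the fibers therefore shows that the hermitian form of $M_Y$ is given by the operator $1-T_Y$.

For $0<t<1$, we call $Y$ \emph{$t$-balanced} if it has positive dimension, generates $A$, and satisfies $T_Y\leqslant t$. The last condition says that $M_Y-(1-t)L$ is nef, so it does not depend on the embedding into $\bC$. All translates of a $t$-balanced subvariety are $t$-balanced. Their stabilizer is finite, since $T_Y$ is the identity on its Lie algebra. Hence they all satisfy \eqref{eq:gap}.

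\begin{lemma}[Heights of translates]\label{lem:translates}
Let $Y$ be $t$-balanced. The function $f_Y(q)=\hh(Y-q)$ on $A(\Qbar)$ is the sum of a constant, an additive function, and a quadratic form which is at least $(1-t)\abs q^2$.
\end{lemma}

\begin{proof}
By the theorem of the cube for canonical metrics, the pullback of $\ov L$ under $x\mapsto x-q$ is the sum of $\ov L$, of a flat bundle depending additively on $q$, and of a bundle of degree $\abs q^2$ from the base field. By multilinearity, $f_Y$ is a polynomial function on the group $A(\Qbar)$.

The Chow form of $Y-q$ defines a morphism from $A$ to a projective space, under which $\mathcal O(1)$ pulls back to a bundle of class $p_{2*}(\Delta^*c_1(L)^{u+1})$. By \eqref{eq:metrics}, $f_Y$ is therefore a Weil height for a $\bQ$-line bundle of class $M_Y$. Its difference from the canonical height of this bundle is a bounded polynomial function, hence a constant. The quadratic part satisfies the stated bound because $M_Y-(1-t)L$ is nef.
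\end{proof}

The largest eigenvalue of $T_Y$ is at least $\dim Y/\dim A$. The next proposition shows that this value can be approached on a quotient.

\begin{proposition}\label{prop:balance}
Let $\epsilon>0$, and let $Y\subset A$ be a subvariety of size at most $D$ which is not a coset. There is a polarized quotient $\phi\colon A\to A'$ of complexity $O_{D,\epsilon}(1)$ such that $Y'=\phi(Y)$ generates $A'$, and
\[ 0<\dim Y'<\dim A',\qquad T_{Y'}\leqslant\frac{\dim Y'}{\dim A'}+\epsilon.\]
\end{proposition}

\begin{proof}
We first work with one pair $(A,Y)$ over $\bC$ and ignore the complexity. Among the nonzero quotients $A'$ generated by the image $Y'$ of $Y$, choose one minimizing $t=\dim Y'/\dim A'$. We have $t>0$. Dividing by a complement of the abelian subvariety generated by $Y-Y$ shows that $t<1$. Rename $(A',Y')$ as $(A,Y)$, with dimensions $g$ and $u$. By minimality,
\begin{equation}\label{eq:semistable}
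 \dim\psi(Y)\geqslant t\dim\psi(A)
\end{equation}
for every homomorphism $\psi$ from $A$ to an abelian variety. We claim that
\[ \Phi(N)=\frac{(N^u\cdot Y)}{(N^g)^t}\]
has positive infimum on the ample cone of $\NS(A)_\bR$. In proving this, we allow constants to depend on $(A,Y)$, but not on $N$.

After an isogeny, $A=\prod_{j=1}^sA_j$, where the $A_j$ are simple of dimension $g_j$ and any two are equal or non-isogenous. Fix polarizations $L_j$, equal on equal factors. We first find an isogeny $(\pi_j)_j\colon A\to\prod_jA_j$ and numbers $\lambda_j>0$ such that
\begin{equation}\label{eq:reduction-theory}
 N-\sum_j\lambda_j\pi_j^*L_j\ \text{ is nef},\qquad \prod_j\lambda_j^{g_j}\gg(N^g).
\end{equation}
The class $N$ splits along the isotypic factors, so for this purpose we may assume $A=A_1^s$. Let $\delta$ be the rank of $\End(A_1)$. Give the lattice $\Lambda=\Hom(A,A_1)$, of rank $s\delta$, the operator norm for the forms $N$ and $L_1$. We can write $N$ as the pullback of the product polarization by an invertible $\alpha\in\End(A)_\bR$. The determinants of $\alpha$ on $\Lambda_\bR$ and on $H_1(A,\bR)$ are powers of the reduced norm of the simple algebra $\End(A)_\bQ$, of degrees $s\delta$ and $2g$. Hence the unit ball in $\Lambda_\bR$ has volume proportional to $(N^g)^{s\delta/2g}$.

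Choose $\pi_j\in\Lambda$ successively, each of least norm outside the $\End(A_1)_\bQ$-span of its predecessors. Then $(\pi_j)_j$ is an isogeny, and the successive minima of index greater than $(j-1)\delta$ are at least $\norm{\pi_j}$. Minkowski's second theorem gives $\prod_j\norm{\pi_j}^\delta\ll(N^g)^{-s\delta/2g}$. Thus $\lambda_j=s^{-1}\norm{\pi_j}^{-2}$ satisfies \eqref{eq:reduction-theory}.

Return to the full product and order its factors so that $\lambda_1\geqslant\dotsb\geqslant\lambda_s$. Define $u_j$ by
\[u_1+\dotsb+u_j=\dim(\pi_1,\dotsc,\pi_j)(Y).\]
Cutting successively by general hyperplanes shows that $(\prod_j(\pi_j^*L_j)^{u_j}\cdot Y)$ is a positive integer. By \eqref{eq:semistable}, the partial sums of the numbers $u_j-tg_j$ are nonnegative, and their total sum is zero. Partial summation gives
\[ (N^u\cdot Y)\geqslant\prod_j\lambda_j^{u_j}\geqslant\prod_j\lambda_j^{tg_j}\gg(N^g)^t,\]
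which proves the claim.

Given a small $\theta>0$, we can therefore choose a polarization $N$ with $\Phi(N)\leqslant(1+\theta^2)\inf\Phi$. Form $T_Y$ with respect to $N$ and put $Q=T_Y-t$, so that $\tr Q=0$ and $\norm Q\leqslant1$. The operator $1-\theta Q$ is the form of the ample class $N_\theta=N-\theta((1-t)N-M_Y)$. With constants depending only on $g$,
\[\begin{aligned}
 \frac{(N_\theta^u\cdot Y)}{(N^u\cdot Y)}&=\int_Y\det(1-\theta P_yQP_y)\,d\nu_Y=1-\theta\tr(QT_Y)+O(\theta^2),\\
 \frac{(N_\theta^g)}{(N^g)}&=\det(1-\theta Q)=1+O(\theta^2).
\end{aligned}\]
Since $\Phi(N_\theta)\geqslant\inf\Phi$, we obtain $\tr(Q^2)=\tr(QT_Y)=O(\theta)$. For small $\theta$ this gives $T_Y\leqslant t+\epsilon$.

It remains to bound the complexity. The triples $(A,L,Y)$ in the statement are parametrized by a scheme of finite type over $\Qbar$. Apply the preceding argument at a geometric generic point of a component, embedding its residue field into $\bC$. The quotient and its polarization extend over a finite cover of a dense open subset. After shrinking it, the images $Y'$ form a flat family and generate their fibers. The complexity and the numbers $(M_{Y'}^j\cdot L'^{\dim A'-j})$ are then constant, and the latter determine the eigenvalues of $T_{Y'}$. Noetherian induction completes the proof.
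\end{proof}

\section{Constructing the auxiliary section}\label{sec:section}

For a nonzero section $s$ of an adelically metrized line bundle on a projective variety $Y$, put $h(s)=\sum_vn_v\log\sup_Y\norm s_v$. Let $Y$ be a subvariety of dimension $u$ of an abelian variety. Let $F$ and $G$ be symmetric ample $\bQ$-line bundles on the latter, with canonical metrics; we also allow $G=0$. The arithmetic Siu inequality \cite[Theorem~2.2]{Yuan2008}, extended to these metrics by uniform approximation, bounds the arithmetic Euler characteristic of $\ell(\ov F-\ov G)|_Y$ below by
\[ \frac{\ell^{u+1}}{(u+1)!}\bigl((\ov F^{u+1}-(u+1)\ov F^u\ov G)\cdot Y\bigr)+o(\ell^{u+1}).\]
For $G=0$ this is the Hilbert--Samuel formula \cite{Zhang1995}. If $F-G$ is big on $Y$, Minkowski's first theorem then gives, for large divisible $\ell$, a nonzero $s\in H^0(Y,\ell(F-G))$ with
\begin{equation}\label{eq:minkowski}
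 h(s)\leqslant\ell\,\frac{\bigl(((u+1)\ov F^u\ov G-\ov F^{u+1})\cdot Y\bigr)}{(u+1)\vol((F-G)|_Y)}+o(\ell).
\end{equation}

Fix $0<t<t'<1$ with $t'$ rational. Let $Y_1,\dotsc,Y_m\subset A$ be $t$-balanced of size at most $D$. Put $Y=\prod_iY_i$, $u_i=\dim Y_i$ and $u=\sum_iu_i$. For positive integers $a_1,\dotsc,a_m$, consider on $A^m$ the bundles
\begin{equation}\label{eq:vojta-bundle}
 \Theta=\sum_ia_i^2p_i^*L,\qquad \Sigma=\frac1m\Bigl(\sum_ia_ip_i\Bigr)^*L,\qquad V=t'\Theta-\Sigma.
\end{equation}
With canonical metrics, $\ov\Sigma$ and $\ov\Theta-\ov\Sigma=\frac1m\sum_{i<j}(a_ip_i-a_jp_j)^*\ov L$ are nef.

\begin{proposition}\label{prop:section}
There is $m\geqslant2$, depending only on $D,t,t'$, with the following property. For all $Y_i$ and $a_i$ as above and all sufficiently large divisible $\ell$, there is a nonzero $s\in H^0(Y,\ell V)$ with
\[ h(s)\ll\ell\sum_ia_i^2H(Y_i).\]
The implied constant depends only on $D,t,t'$.
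\end{proposition}

\begin{proof}
We first bound the volume. At a smooth complex point $y$ of $Y$, equip the tangent space with the form of $\Theta$, and map it to $\Lie A$ by $E(\xi)=m^{-1/2}\sum_ia_i\xi_i$. The form of $V$ is given by the operator $t'-E^*E$, and
\[ EE^*=\Pi(y)\coloneqq\frac1m\sum_iP_{y_i}.\]
The operators $E^*E$ and $EE^*$ have the same nonzero eigenvalues. Hence $c_1(V)$ is positive at $y$ when $\Pi(y)<t'$, and on $Y$
\[ c_1(V)^u=t'^{\,u-g}\det(t'-\Pi)\,c_1(\Theta)^u.\]

The probability measure $c_1(\Theta)^u/(\Theta^u\cdot Y)$ is $\prod_i\nu_{Y_i}$. For this measure the $P_{y_i}$ are independent. So $\Pi$ has mean $\frac1m\sum_iT_{Y_i}\leqslant t$ and variance at most $g/m$ in the Hilbert--Schmidt norm. Put $\delta=(t'-t)/2$ and $p=g/(m\delta^2)$. By Chebyshev's inequality, $t'-\Pi\geqslant\delta$ outside a set of measure at most $p$. Moreover $\abs{\det(t'-\Pi)}\leqslant1$ everywhere, since $0\leqslant\Pi\leqslant1$.

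By the holomorphic Morse inequalities \cite{Demailly1985}, applied on a resolution of $Y$, the volume of $V|_Y$ is at least the integral of $c_1(V)^u$ over the set where $c_1(V)$ has at most one negative eigenvalue. Choosing $m$ so that $p\leqslant\delta^g/4$ for all $g\leqslant D$, we obtain
\begin{equation}\label{eq:volume}
 \vol(V|_Y)\geqslant t'^{\,u-g}\bigl((1-p)\delta^g-p\bigr)(\Theta^u\cdot Y)\gg(\Theta^u\cdot Y).
\end{equation}

Now take $F=(1+t')\Theta$ and $G=\Theta+\Sigma$ in \eqref{eq:minkowski}. The bundles $\ov F$, $\ov G$, $2\ov\Theta-\ov F$ and $2\ov\Theta-\ov G$ are nef. Therefore $(\ov F^{u+1}\cdot Y)\geqslant0$, and
\[ (\ov F^u\ov G\cdot Y)\leqslant2^{u+1}(\ov\Theta^{u+1}\cdot Y)=2^{u+1}(u+1)(\Theta^u\cdot Y)\sum_ia_i^2\hh(Y_i).\]
Together with \eqref{eq:volume} and $\max\{1,\hh(Y_i)\}\leqslant H(Y_i)$, this proves the proposition.
\end{proof}

\section{The index is large}\label{sec:index}

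Let $Y\subset A\subset\bP^n$ have bounded size and dimension $u\geqslant1$. After a linear change of coordinates with bounded integer coefficients, $\rho=[X_0:\dotsb:X_u]$ defines a finite morphism $Y\to\bP^u$. It is generically \'etale. Among the equations provided by the Chow form we can thus choose $F_1,\dotsc,F_{n-u}$ such that
\[J=\det(\partial F_i/\partial X_j)_{1\leqslant i\leqslant n-u,\ u<j\leqslant n}\]
does not vanish identically on $Y$. Fix these choices, and call $x\in Y(\Qbar)$ \emph{regular} if $X_0J$ does not vanish at $x$. At such a point $Y$ is smooth and $\rho$ is \'etale. By \eqref{eq:bezout}, the other points lie in boundedly many subvarieties $Z\subsetneq Y$ of bounded degree with $H(Z)\ll H(Y)$.

For a symmetric integer matrix $B$ of order $m$, put $\norm B=\sum_{i,j}\abs{B_{ij}}$ and
\[ L(B)=\sum_iB_{ii}\,p_i^*L+\sum_{i<j}B_{ij}\bigl((p_i+p_j)^*L-p_i^*L-p_j^*L\bigr).\]
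With its canonical metric, this bundle on $A^m$ has height $\sum_{i,j}B_{ij}\langle x_i,x_j\rangle$. For a section $s$ on a product, a smooth point $x$, and positive weights $\omega=(\omega_i)$, the index $\ind_\omega(s;x)$ is the least value of $\sum_i\abs{\kappa_i}/\omega_i$ over the monomials in the Taylor expansion of $s$ at $x$. Here $\kappa_i$ is the exponent of the local coordinates on the $i$-th factor. The following estimate is proved in the appendix.

\begin{lemma}\label{lem:cauchy}
Let $Y_1,\dotsc,Y_m\subset A$ have positive dimension and size at most $D$, and let $x_i\in Y_i(\Qbar)$ be regular. For every $\theta>0$ there is $c=c(D,m,\theta)$ such that every nonzero section $s$ of any $L(B)$ on $\prod_iY_i$ satisfies, for all positive weights $\omega$,
\[\begin{split}
 -\sum_{i,j}B_{ij}\langle x_i,x_j\rangle\leqslant{}& h(s)+\theta\norm BH_A\\
 &+c\,\ind_\omega(s;x)\max_i\omega_i\bigl(\abs{x_i}^2+H(Y_i)\bigr).
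\end{split}\]
\end{lemma}

With one factor, the lemma gives a uniform form of Zhang's inequality with no loss in the constant. Quantitative statements of this kind go back to David and Philippon \cite{DavidPhilippon2002}.

\begin{proposition}\label{prop:balls}
Let $Y$ be $t$-balanced of size at most $D$, and let $0<\delta<1$. For every $q\in A(\Qbar)$, the set
\[ \{x\in Y(\Qbar):\abs{x-q}^2\leqslant(1-\delta)f_Y(q)\}\]
lies in $O_{D,\delta}(1)$ proper subvarieties of $Y$ of degree $O_{D,\delta}(1)$.
\end{proposition}

\begin{proof}
Replacing $Y$ by $Y-q$, we may assume $q=0$. Put $f=\hh(Y)$, so that $H_A\leqslant H(Y)\ll f$ by \eqref{eq:gap}. By \eqref{eq:minkowski} with $G=0$, there are $\ell\geqslant1$ and a nonzero $s\in H^0(Y,\ell L)$ with $h(s)\leqslant-\ell(1-\delta/2)f$. Apply Lemma~\ref{lem:cauchy} with $m=1$, choosing $\theta$ in terms of $D$ and $\delta$ so that $\theta H_A\leqslant\delta f/4$. At every regular point $x$ of our set we get
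\[ \ell\delta f/4\ll\mult_x(s)\,f.\]
Thus the divisor $\rho_*\divi(s)$ on $\bP^u$, of degree $\ell\deg Y$, has multiplicity $\gg\ell$ at $\rho(x)$.

By the theorem of Waldschmidt and Skoda \cite{Waldschmidt1977,Skoda1977}, if a divisor of degree $a$ on $\bP^u_\bC$ has multiplicity at least $b$ at each point of a finite set, then that set lies on a hypersurface of degree at most $ua/b$. The same follows for infinite sets, since forms of a given degree make up a finite-dimensional space. The points $\rho(x)$ therefore lie on one hypersurface of bounded degree. Take its inverse image under $\rho$, together with the non-regular locus.
\end{proof}

For several factors we need Faltings's product theorem, in the explicit form due to R\'emond \cite{Remond2001}. The following is the case over $\Qbar$ of the formulation in \cite[Theorem~4.2]{Jiang2026}, with the constants suppressed.

\begin{theorem}\label{thm:product}
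Given $u_1,\dotsc,u_m\geqslant1$ and $\iota>0$, there is a constant $c$ with the following property. Let $G$ be a nonzero form of multidegree $\omega$ on $\prod_i\bP^{u_i}$, with all $\omega_i\geqslant1$ and $\omega_i/\omega_{i+1}\geqslant c$ for $i<m$. If $\ind_\omega(G;y)\geqslant\iota$, then there are $l$ and a nonzero form $U$ on $\bP^{u_l}$ such that
\[ U(y_l)=0,\qquad\deg U\leqslant c,\qquad \omega_lh(U)\leqslant c\Bigl(h(G)+\sum_i\omega_i\Bigr).\]
\end{theorem}

A \emph{$\tau$-cone} is a set $\{x:\langle x,w\rangle\geqslant\sqrt\tau\,\abs x\}$, where $w$ is a unit vector. In the next statement any $\tau>t$ is allowed, whatever the degrees.

\begin{proposition}[Vojta inequality for wide cones]\label{prop:vojta}
Let $0<t<\tau<1$. There are $m$ and $c$, depending only on $D,t,\tau$, with the following property. Let $Y_1,\dotsc,Y_m\subset A$ be $t$-balanced of size at most $D$, and let $0<\eta\leqslant1/c$. Suppose that points $x_i\in Y_i(\Qbar)$ lie in one $\tau$-cone of $A(\Qbar)\otimes\bR$ and satisfy
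\[ H(Y_i)\leqslant\eta\abs{x_i}^2\quad(1\leqslant i\leqslant m),\qquad\abs{x_{i+1}}\geqslant c\abs{x_i}\quad(1\leqslant i<m).\]
Then some $x_l$ lies in a subvariety $Z\subsetneq Y_l$ with $\deg Z\leqslant c$ and $H(Z)\leqslant c\eta\abs{x_l}^2$.
\end{proposition}

\begin{proof}
Fix a rational $t'\in(t,\tau)$ and take $m$ from Proposition~\ref{prop:section}. Implied constants below do not depend on $c$ or $\eta$. We may assume that every $x_i$ is regular, as otherwise a component of the non-regular locus serves as $Z$.

Put $a_i=\lceil R/\abs{x_i}\rceil$ for a large real $R$. Then $a_i\abs{x_i}/R\to1$ as $R\to\infty$, and the cone condition gives $\abs{\sum_ia_ix_i}\geqslant\sqrt\tau\,mR$. For $R$ large enough we thus have $a_i\abs{x_i}\leqslant2R$ and
\begin{gather}
 h_V(x)=t'\sum_ia_i^2\abs{x_i}^2-\frac1m\abs[\Big]{\sum_ia_ix_i}^2\leqslant-\frac{\tau-t'}2\,mR^2,\label{eq:negative}\\
 E\coloneqq\sum_ia_i^2H(Y_i)\leqslant4m\eta R^2.\label{eq:error}
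\end{gather}
Let $s$ be the section of Proposition~\ref{prop:section}, so $h(s)\ll\ell E$. We have $\ell V=L(B)$ with $\norm B\leqslant2\ell\sum_ia_i^2$, and hence $\norm BH_A\leqslant2\ell E$. Put $\omega_i=\ell a_i^2\prod_j\deg Y_j$. Lemma~\ref{lem:cauchy} with $\theta=1$, together with \eqref{eq:negative} and \eqref{eq:error}, gives
\[ \ell R^2\ll\eta\ell R^2+\ind_\omega(s;x)\,\ell R^2.\]
If $c$ is large, then $\eta$ is small, and $\ind_\omega(s;x)\gg1$.

Let $\rho=\prod_i\rho_i$, and let $G$ be a form on $\prod_i\bP^{u_i}$ with divisor $\rho_*\divi(s)$. Since $\rho$ is finite and is \'etale at $x$, a local equation of $\divi(s)$ divides $G$ in the completed local ring. Thus $\ind_\omega(G;\rho(x))\gg1$. Since $\Theta-V$ is nef, the projection formula shows that $G$ has degree at most $\omega_i$ in the $i$-th block.

To bound $h(G)$, let $\ov N_i$ be the pullback under $\rho_i$ of $\mathcal O(1)$ with the maximum metric. It is nef, with underlying bundle $L|_{Y_i}$. Discarding coordinates increases the maximum metric. So, by \eqref{eq:metrics}, replacing one factor $\ov N_i$ by $\ov L$ in an intersection number of these two bundles on $Y_i$ decreases it by at most $O(H_A)$. Therefore
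\[ (\ov L\,\ov N_i^{u_i}\cdot Y_i)\leqslant(\ov L^{u_i+1}\cdot Y_i)+O(H_A)\ll H(Y_i).\]
The height of $G$, taken with Mahler measures at the archimedean places, equals
\[\begin{split}
 \Bigl(\prod_i\ov N_i^{u_i}\cdot\divi(s)\Bigr)
 &=\ell\Bigl(\ov V\prod_i\ov N_i^{u_i}\cdot Y\Bigr)+\sum_vn_v\int\log\norm s_v\prod_ic_1(\ov N_i)_v^{u_i}\\
 &\leqslant\ell\Bigl(\ov\Theta\prod_i\ov N_i^{u_i}\cdot Y\Bigr)+h(s)\prod_i\deg Y_i\ll\ell E.
\end{split}\]
It differs from $h(G)$ by $O(\sum_i\omega_i)$. Hence $h(G)+\sum_i\omega_i\ll\ell E$.

Multiply $G$ by a monomial to make its multidegree exactly $\omega$. This keeps its height and does not lower its index. As $\omega_i/\omega_{i+1}\geqslant c^2/4$, Theorem~\ref{thm:product} applies when $c$ is large. It gives $l$ and a form $U$ of bounded degree vanishing at $\rho_l(x_l)$, with
\[h(U)\ll E/a_l^2\ll\eta\abs{x_l}^2.\]
The form $U\circ\rho_l$ is nonzero on $Y_l$. By \eqref{eq:bezout}, a component of its zero locus through $x_l$ has the required properties.
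\end{proof}

\section{Completing the count}\label{sec:count}

Fix $d$, $e$ and $0<\epsilon<1/(4d+4)$, and keep the numbers $t_k$ of \eqref{eq:base}. They increase with $k$. In this section all simple factors of $A$ have dimension at least $e$; this property passes to subvarieties and quotients that are abelian varieties. Put
\[ \tau_k=t_k+3\epsilon,\qquad\cN_k=(1-t_k-4\epsilon)^{-r/2}\quad(1\leqslant k\leqslant d),\qquad\cN_0=1.\]
The unit sphere in $\bR^r$ can be covered by $(\sin\vartheta)^{-r+o(r)}$ caps of a fixed angular radius $\vartheta<\pi/2$ \cite{Rogers1963}. Thus a Euclidean space of dimension at most $r$ is covered by $O(\cN_k)$ of its $\tau_k$-cones.

If $Y$ has dimension $k\leqslant d$, the quotient in Proposition~\ref{prop:balance} satisfies $\dim A'\geqslant\max\{\dim Y'+1,e\}$. Consequently
\begin{equation}\label{eq:ratio}
 \frac{\dim Y'}{\dim A'}\leqslant t_{\dim Y'}\leqslant t_k.
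\end{equation}

\begin{proposition}\label{prop:step}
Let $X\subset A$ be $(t_u+\epsilon)$-balanced, of dimension $u\leqslant d$ and size at most $D$. If $\Gamma$ has rank at most $r$, then $X\cap\Gamma$ lies in $O(\cN_u\cN_{u-1})$ proper subvarieties of $X$ of bounded degree.
\end{proposition}

\begin{proof}
Replace $\Gamma$ by its division group, whose image is dense in $W=\Gamma\otimes\bR$. By Lemma~\ref{lem:translates}, $f_X$ extends to a quadratic polynomial on $W$. It attains its minimum at some $q_0$, this minimum is positive by \eqref{eq:gap}, and
\[ f_X(q)\geqslant f_X(q_0)+(1-t_u-\epsilon)\abs{q-q_0}^2.\]
After replacing $X$ by $X-\gamma$, for a point $\gamma\in\Gamma$ close enough to $q_0$, we may therefore assume that
\begin{equation}\label{eq:centered}
 f_X(q)\geqslant(1-t_u-2\epsilon)\abs q^2\qquad(q\in W).
\end{equation}
By a \emph{shell} we mean a set $\{R\leqslant\abs x\leqslant2R\}$ with $R>0$.

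\smallskip
\emph{Step 1: one shell.} We claim that the points of $X\cap\Gamma$ in one shell and one $\tau_u$-cone of $W$ lie in boundedly many proper subvarieties of bounded degree. Let $w$ be the axis of the cone. For such a point $x$, put $q_x=\abs xw/\sqrt{\tau_u}$. Then
\[ \abs{x-q_x}^2\leqslant\abs{q_x}^2-\abs x^2=(1-t_u-3\epsilon)\abs{q_x}^2.\]
By \eqref{eq:centered} there is $\delta>0$, depending only on $\epsilon$, such that $\abs{x-q}^2\leqslant(1-\delta)f_X(q)$ whenever $\abs{q-q_x}\leqslant\delta R$. The vectors $q_x$ lie on a segment of length $O(R)$, so boundedly many $q\in\Gamma$ suffice for all $x$. Proposition~\ref{prop:balls} proves the claim. In particular, a whole shell requires $O(\cN_u)$ subvarieties.

\smallskip
\emph{Step 2: levels.} We choose degree bounds $D=D_u\leqslant D_{u-1}\leqslant\dotsb\leqslant D_0$ in this order. Given $D_k$, Proposition~\ref{prop:balance}, Lemma~\ref{lem:quotients} and \eqref{eq:ratio} provide a bounded list of polarized quotients of bounded complexity with the following property. Every $Y\subset X$ of dimension $k$ and degree at most $D_k$, other than a coset, has a $(t_k+\epsilon)$-balanced image of bounded size in one of them. For $k=u$ we use only the identity of $(A,L)$. Let $m_k,c_k\geqslant1$ be the constants of Proposition~\ref{prop:vojta} for these images, with $t=t_k+\epsilon$ and $\tau=\tau_k$. Choose $D_{k-1}\geqslant D_k$ to bound the degrees of the components of $Y\cap\phi^{-1}(Z')$, for all such $Y$ and $\phi$ and all $Z'$ with $\deg Z'\leqslant c_k$.

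Next choose $1/2=\eta_0\geqslant\eta_1\geqslant\dotsb\geqslant\eta_u>0$ in this order. We take $\sqrt{\eta_k}/\eta_{k-1}$ small enough for Step~3, in terms of $D,d,e,\epsilon$ only. The \emph{level} of $x\in X\cap\Gamma$ is the least $k\leqslant u$, if there is one, for which some subvariety $Y$ satisfies
\begin{equation}\label{eq:level}
 x\in Y\subset X,\qquad\dim Y\leqslant k,\qquad\deg Y\leqslant D_k,\qquad H(Y)\leqslant\eta_k\abs x^2.
\end{equation}
Fix such a subvariety $Y_x$ for the least $k$. By minimality its dimension is $k$. No point has level $0$, because $H(\{x\})>\abs x^2$.

A point without a level satisfies $\abs x^2<H(X)/\eta_u\ll f_X(0)$. Those with $\abs x^2\leqslant f_X(0)/2$ are covered by Proposition~\ref{prop:balls} with $q=0$. The others lie in boundedly many shells, and require $O(\cN_u)$ subvarieties by Step~1.

If $Y_x$ is a coset $x+B$, then $B$ is one of boundedly many nonzero abelian subvarieties. For each of them fix a point $\beta\in B$ outside the finite stabilizer of $X$. Then $x$ lies in the proper closed subset $X\cap(X-\beta)$, which has boundedly many components of bounded degree. We discard these points too.

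\smallskip
\emph{Step 3: the number of shells.} Let $x$ be a remaining point, of level $k$. Choose $\phi$ in the $k$-th list such that $\phi(Y_x)$ is $(t_k+\epsilon)$-balanced. In the next two paragraphs, implied constants do not depend on $\eta_1,\dotsc,\eta_u$.

There is no subvariety $Z'\subsetneq\phi(Y_x)$ through $\phi(x)$ with
\begin{equation}\label{eq:forbidden}
 \deg Z'\leqslant c_k,\qquad\mu(Z')\ll\sqrt{\eta_k}\,\abs x^2.
\end{equation}
Otherwise, by Lemma~\ref{lem:quotients}, a component $Z$ of $Y_x\cap\phi^{-1}(Z')$ through $x$ would have dimension less than $k$, degree at most $D_{k-1}$, and $H(Z)\ll\sqrt{\eta_k}\abs x^2$. For $\sqrt{\eta_k}/\eta_{k-1}$ small, $x$ would then have level less than $k$. Taking $Z'=\{\phi(x)\}$, we deduce that
\begin{equation}\label{eq:comparable}
 \sqrt{\eta_k}\,\abs x^2\leqslant\abs{\phi(x)}^2\ll\abs x^2,\qquad H(\phi(Y_x))\ll\sqrt{\eta_k}\,\abs{\phi(x)}^2.
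\end{equation}

Cover $\phi(W)$ by $O(\cN_k)$ of its $\tau_k$-cones. Sort the remaining points into classes according to $k$, to $\phi$, and to a cone containing $\phi(x)$. Suppose that one class contains $x_1,\dotsc,x_{m_k}$ with $\abs{\phi(x_{i+1})}\geqslant c_k\abs{\phi(x_i)}$. By \eqref{eq:comparable}, Proposition~\ref{prop:vojta} applies to the points $\phi(x_i)\in\phi(Y_{x_i})$ with some $\eta\ll\sqrt{\eta_k}$. It produces a subvariety as in \eqref{eq:forbidden} for one of the $x_i$, which is impossible.

In each class, the numbers $\abs{\phi(x)}$ therefore lie in fewer than $m_k$ intervals of the form $[R,2c_kR]$. By \eqref{eq:comparable}, the class lies in boundedly many shells.

There are $O(\cN_u)$ classes of level $u$. For these $\phi$ is the identity, so each lies in one $\tau_u$-cone of $W$ and requires $O(1)$ subvarieties by Step~1. There are $O(\cN_{u-1})$ classes of lower level, and each requires $O(\cN_u)$ subvarieties. This proves the proposition.
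\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $K=\Qbar$. We may assume that $X\cap\Gamma$ is nonempty and, after a translation, that $0\in X$. Replace $A$ by the abelian subvariety generated by $X$, and the given bundle $L$ by $4(L+[-1]^*L)$. Now $A$ is a sum of at most $g$ copies of $X-X$, so its degree is bounded in terms of $g$ and $D$. Thus $X$ has bounded size.

We show by induction on $j\leqslant d$, for every bound on the size, that if $\dim X\leqslant j$ then $X\cap\Gamma$ is covered by
\[ O\Bigl(\prod_{k=1}^j\cN_k\cN_{k-1}\Bigr)\]
cosets of bounded degree contained in $X$. This is clear if $X$ is a coset, and in particular if $j=0$. Otherwise let $\phi$ be given by Proposition~\ref{prop:balance}. By \eqref{eq:ratio}, Proposition~\ref{prop:step} applies to $\phi(X)$ and $\phi(\Gamma)$. Taking inverse images and using Lemma~\ref{lem:quotients}, we cover $X\cap\Gamma$ by $O(\cN_j\cN_{j-1})$ proper subvarieties of $X$ of bounded degree. The induction hypothesis applies to each of them. The growth of the degrees affects only the implied constant. For $\epsilon$ small in terms of $\varepsilon$ and $d$, we have $\prod_{k\leqslant d}\cN_k\cN_{k-1}\leqslant(b(d,e)+\varepsilon)^r$. This proves the theorem over $\Qbar$, with cosets of bounded degree.

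For general $K$, let $M$ be the integer part of the bound just obtained, and let $\Xi$ be a finite subset of $X(K)\cap\Gamma$. Spread out $A$, $L$, $X$ and $\Xi$ over a variety over $\Qbar$. At a Zariski dense set of closed points, the geometric endomorphism ring of $A$ is unchanged \cite{Noot1995}, and $X$ stays integral of the same dimension and degree. The condition involving $e$ holds at these points, and the rank of the group generated by $\Xi$ does not increase. Hence the specialization of $\Xi$ is covered by $M$ cosets of bounded degree contained in the specialization of $X$. This condition is constructible, so it holds for $\Xi$ itself.

Finally, $M$-tuples of cosets of bounded degree in $X$ are parametrized by a scheme of finite type over $K$, on which covering a given point is a closed condition. Since this scheme is noetherian, one tuple covers all of $X(K)\cap\Gamma$.
\end{proof}

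\appendix

\section{A Cauchy estimate in families}\label{app:cauchy}

We prove Lemma~\ref{lem:cauchy}. Estimates of this type are standard in Vojta's method. The point requiring care is the arbitrarily small coefficient $\theta$, which Proposition~\ref{prop:balls} needs. Work over a number field containing all the data. We write $C_v$ for a sufficiently large constant depending on $D$ if $v$ is archimedean, and for $1$ otherwise. Distances in $\bP^n(\bC_v)$ are
\[ d_v(P,P')=\frac{\max_{i,j}\abs{P_iP'_j-P_jP'_i}_v}{\max_i\abs{P_i}_v\max_j\abs{P'_j}_v}.\]

\emph{Local frames.} Let $N\geqslant1$ be an integer, to be chosen at the end, and consider $\psi\colon A^2\to A$, $\psi(P,Q)=N(P+Q)$. This morphism is defined over the affine base $S$ of Section~\ref{sec:reduction}. By functoriality of distance functions \cite{Silverman1987}, it is Lipschitz at each place. The logarithm of its Lipschitz constant is $O_N(\log^+\abs\sigma_v)$, up to a term which depends only on $N$, $S$ and the place of $\bQ$ below $v$, and which vanishes at almost all places.

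Fix $(P,Q)$ and a coordinate of largest absolute value at $\psi(P,Q)$. On the open ball of radius $1/C_v$ around $\psi(P,Q)$, this coordinate has norm between $1/C_v$ and $1$ for the maximum metric. Pull it back by $\psi$, and use \eqref{eq:metrics} and $[N]^*\ov L=N^2\ov L$. We obtain numbers $\lambda_v\geqslant0$, almost all zero, with
\[\sum_vn_v\lambda_v\ll_NH_A,\]
such that $N^2(p_1+p_2)^*L$ has a frame on any product of two open balls of radius $\exp(-\lambda_v)$. The logarithm of the canonical norm of this frame varies by at most $2\gamma_v+\log C_v$. Setting $Q=0$ gives the same for $N^2L$. Taking tensor products, we find that $N^2L(B)$ has a frame $\mathbf e_v$ on the product of the balls of radius $\exp(-\lambda_v)$ around the $x_i$, and that $\log\norm{\mathbf e_v}_v$ varies there by at most some $o_v$, where
\begin{equation}\label{eq:oscillation}
 \sum_vn_vo_v\leqslant c_0\norm BH_A.
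\end{equation}
Here $c_0$ depends only on $D$, and not on $N$.

\emph{Local coordinates.} Consider one factor $Y_i$, in the affine chart $X_0\neq0$ with origin moved to $x_i$. Write the coordinates as $(z,w)$, where $z$ consists of the first $u_i$ of them. Multiplying the equations $F_j=0$ by the inverse of their Jacobian matrix in $w$ at $x_i$ puts them in the form $w=\Psi(z,w)$. The polynomial map $\Psi$ has bounded degree, no constant term, and no term of total degree one in $w$ alone. If $R_{i,v}$ is the maximum of $1$ and the absolute values of its coefficients, then
\[ \sum_vn_v\log R_{i,v}\ll\abs{x_i}^2+H(Y_i).\]
By the contraction principle, the solution $w(z)$ converges for $\abs z_v<(C_vR_{i,v})^{-3}$ and satisfies $\abs{w(z)}_v\leqslant C_vR_{i,v}\abs z_v$. The linear change of coordinates of Section~\ref{sec:index} alters distances by factors whose logarithms have bounded weighted sum. Hence there are radii $r_{i,v}\leqslant1$, almost all equal to $1$, such that the polydisc $\abs z_v<r_{i,v}$ maps into the ball of radius $\exp(-\lambda_v)$ around $x_i$, and
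\begin{equation}\label{eq:radii}
 \sum_vn_v\log(1/r_{i,v})\ll_N\abs{x_i}^2+H(Y_i).
\end{equation}

\emph{The product formula.} Expand $s^{N^2}=\mathbf e_v\sum_\kappa c_{\kappa,v}z^\kappa$ on the product of these polydiscs, and choose $\kappa$ realizing the index of $s^{N^2}$. Thus
\[\sum_i\abs{\kappa_i}/\omega_i=N^2\ind_\omega(s;x).\]
All terms of smaller weight vanish. Therefore $\zeta=c_{\kappa,v}\mathbf e_v(x)$ does not depend on the frame; it is a nonzero algebraic element of the fiber of $N^2L(B)$ at $x$, the same for every $v$. Cauchy's inequality gives
\[ \log\norm\zeta_v\leqslant N^2\log\sup\norm s_v+o_v+\sum_i\abs{\kappa_i}\log(1/r_{i,v}).\]
The weighted sum of the left-hand sides is $-N^2\sum_{i,j}B_{ij}\langle x_i,x_j\rangle$. Sum over $v$, use \eqref{eq:oscillation} and \eqref{eq:radii}, and divide by $N^2$. Choosing $N$ with $c_0/N^2\leqslant\theta$ proves the lemma.\qed

\end{document}
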